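\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\br{\mathbb R}
\def\bc{\mathbb C}
\def\bp{\mathbb P}
\def\cm{\mathcal M}
\def\co{\mathcal O}
\def\p{\partial}
\def\Re{{\rm Re}\,}
\def\mand{\quad\mbox{and}\quad}

\begin{document}

\title{The Oka property of flag domains and some generalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cycles in an open $G_\br$-orbit on a complex flag manifold are usually parametrized by the Akhiezer-Gindikin domain, which gives a Stein and hyperbolic manifold. We show that the orbit itself is of the opposite nature: it is an Oka manifold unless it is fibered over a bounded symmetric domain. The group plays only a small part in this. We prove that a connected complex manifold is Oka whenever each of its points lies on a very free rational curve. It follows that all rationally connected projective manifolds, in particular all Fano manifolds, and all twistor spaces of anti-self-dual four-manifolds are Oka.
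\end{abstract}

\maketitle

\section{Introduction}

\bigskip
\noindent 1.1 Flag domains and their cycles

\bigskip
We fix a connected real form $G_\br$ of a connected complex semisimple Lie group $G_\bc$, a maximal compact subgroup $K\subset G_\br$ and its complexification $K_\bc$. Consider a flag manifold $X=G_\bc/P$ of positive dimension. Each closed $K_\bc$-orbit $S$ on $X$ is a $K$-orbit and lies in a unique open $G_\br$-orbit $S'$, and all open orbits arise in this way (\cite{W}, \cite{M1}). The orbit $S'$ is called a ``flag domain'' and the translates $xS\subset S'$ are its ``cycles''.

Let $D\subset G_\bc$ be the Akhiezer-Gindikin domain (\cite{AG}). It is a connected open set containing $G_\br$. Matsuki gave in \cite{M2} a direct proof that $xS\subset S'$ for all $x\in D$. Thus
\begin{equation}
S'=DS. \tag{1.1}
\end{equation}
If $G_\br$ is simple and $S\ne X$ is of nonholomorphic type, then $D$ is the whole identity component of $\{x\in G_\bc\mid xS\subset S'\}$. Moreover $D/K_\bc$ is Stein and Kobayashi hyperbolic. (See \cite{FH}, \cite{M3} and the references there.)

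These results describe the space of cycles. This paper is about the complex analysis of the domain $S'$ which the cycles sweep out. A complex manifold $Y$ is called an ``Oka manifold'' if every holomorphic map from a neighborhood of a compact convex set $L\subset\bc^n$ to $Y$ is a uniform limit on $L$ of holomorphic maps $\bc^n\to Y$, for every $n$. By Forstneri\v c's theorem (\cite{F1}, \cite{F2}), this is equivalent to the Oka principle with approximation and interpolation for maps from Stein manifolds to $Y$. In particular, every continuous map from a Stein manifold to such a $Y$ is homotopic to a holomorphic one.

We say that $S$ is ``degenerate'' if its image in $G_\bc/Q$ is a point for some parabolic subgroup $Q$ with $P\subset Q\ne G_\bc$. In that case $S'$ is fibered over a bounded symmetric domain. This never happens when $G_\br$ is simple and of non-Hermitian type.

\begin{theorem} \ The following three conditions are equivalent.

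{\rm (i)} \ $S'$ is an Oka manifold.

{\rm (ii)} \ Every bounded holomorphic function on $S'$ is constant.

{\rm (iii)} \ $S$ is not degenerate.

\noindent If they hold, then $US$ is an Oka manifold for every nonempty connected open subset $U$ of $G_\bc$.
\end{theorem}

\begin{remark} \ {\rm The equivalence of (ii) and (iii) goes back to Wolf \cite{W}. Such domains are known to be connected by chains of cycles and of rational curves (\cite{Hu}, \cite{GRT}) and to be pseudoconcave (\cite{HHL}). The complement of a closed ball in $\bp^n\ (n\ge 2)$, which is an orbit of $SU(n,1)$, is Oka by the work of Kusakabe \cite{Ku2} and Forstneri\v c and Wold \cite{FW}. Their method needs a holomorphically convex complement. As far as we know, the question was open already for the $SU(2,2)$-orbit
$$\{[z]\in\bp^3\mid |z_0|^2+|z_1|^2>|z_2|^2+|z_3|^2\}.$$
Note that the hyperbolicity of $D/K_\bc$ rules out entire families of cycles. So the cycles do not directly give the sprays required by Gromov's criterion \cite{Gr}.
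}\end{remark}

\bigskip
\noindent 1.2 Generalization to complex manifolds with rational curves

\bigskip
Let $Y$ be a complex manifold of dimension $d\ge 1$. A holomorphic map $C:\bp^1\to Y$ is called a ``very free rational curve'' if
$$C^*TY\cong\co(a_1)\oplus\cdots\oplus\co(a_d)\quad\mbox{with all }a_i\ge 1.$$
The domains in Theorem 1 contain such a curve through each point (Proposition 4), and this is all that we use about them. Our main result is the following. Here $Y$ need not be compact, K\"ahler or homogeneous.

\begin{theorem} \ Let $Y$ be a connected complex manifold. If every point of $Y$ lies on a very free rational curve, then $Y$ is an Oka manifold.
\end{theorem}

\begin{remark} \ {\rm (i) \ For projective $Y$ the hypothesis means that $Y$ is rationally connected. It has been a problem whether such a manifold is Oka, or even whether it admits a dominant holomorphic map from $\bc^d$ (see \cite{CW}, \cite{AF}). Affirmative answers were known for special classes, such as uniformly rational varieties \cite{AKZ} and cubic hypersurfaces \cite{KZ}. The general results that we know of concern maps from Riemann surfaces: dense entire curves \cite{CW} and Runge type theorems (\cite{Go}, \cite{AF}, and \cite{BW} for a related algebraic property).

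(ii) \ One very free curve is not enough. A domain in $\bp^2$ which contains a line and has a strongly pseudoconvex boundary point carries a nonconstant bounded plurisubharmonic function, so it is not Oka.

(iii) \ Our maps are transcendental. We prove nothing about unirationality.
}\end{remark}

The proof is organized as follows. In Section 2 we define a ``bridge'' from a holomorphic map $f:L\to Y$. It is a holomorphic family of rational curves which start at the points $f(x)$ and whose two ends can be moved independently. The hypothesis gives bridges when $L$ is a point. Our aim is to obtain them for all convex $L$.

In Section 3 we use bridges in $n-1$ variables to approximate maps in $n$ variables. We insert rational curves over many small discs, so that the $\bar\p$-error is concentrated on a set of small area. The essential point is that the resulting map comes with deformations of a size $\rho$ which does not depend on the accuracy of the approximation (Proposition 1). Hence the given map is exactly one of these deformations. In Section 4 we slide it along the approximating rational curves, and this produces a bridge in $n$ variables (Proposition 2). This is the step that closes the induction, and Theorem 2 follows. Theorem 1 is deduced in Section 5.

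Several tools are borrowed. The use of rational curves to cancel a $\bar\p$-error is the idea of Gournay's theorem \cite{Go}, and the removal of discs imitates the classical theorem of Hartogs and Rosenthal. Correcting an almost holomorphic map through auxiliary variables is a method of Rosay \cite{R} and Forstneri\v c \cite{F2}. The reduction to one half-space at a time is used in \cite{F1} and \cite{Ku1}.

\bigskip
\noindent 1.3 Application to Fano manifolds and twistor spaces

\bigskip
\noindent {\bf Corollary.}\quad {\it Each of the following manifolds $Y$ is Oka, and there is a surjective holomorphic map $\bc^{\dim Y}\to Y$.

{\rm (i)} \ Rationally connected projective manifolds, in particular Fano manifolds.

{\rm (ii)} \ Twistor spaces of connected anti-self-dual four-manifolds.

{\rm (iii)} \ Quotients $\Gamma\backslash S'$, where $S$ is not degenerate and $\Gamma\subset G_\br$ acts freely and properly discontinuously on $S'$.

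\noindent Moreover, every finitely presented group is the fundamental group of a compact Oka manifold of dimension three.}

\bigskip
Proof. \ We check the hypothesis of Theorem 2. A rationally connected projective manifold has a very free curve through every point, and Fano manifolds are rationally connected (\cite{Ko} IV.3.9 and V.2.13). A twistor space is fibered by smooth rational curves with normal bundle $\co(1)\oplus\co(1)$ (\cite{AHS}), and these are very free. In (iii) we take the images of the curves given by Proposition 4. Every connected Oka manifold is the image of a holomorphic map from the affine space of the same dimension (\cite{F3}). Finally, every finitely presented group is the fundamental group of a compact twistor space by Taubes' theorem \cite{T}. \hfill q.e.d.

\bigskip
For example, (i) contains all smooth hypersurfaces of degree at most $n$ in $\bp^n\ (n\ge 2)$, and (iii) contains the non-classical period domains of Hodge theory.

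\section{Charts and bridges}

In Sections 2, 3 and 4, the manifold $Y$ is as in Theorem 2 and $d=\dim Y$. A ``convex set'' is always nonempty and compact. A holomorphic map on a compact set means a holomorphic map on some neighborhood of it. We use the maximum norm and write $\Delta_r=\{w\in\bc^d\mid |w|<r\}$. Partial derivatives of maps into $Y$ are computed in holomorphic coordinates, so they take values in the holomorphic tangent bundle $TY$.

Let $L\subset\bc^n$ be a convex set and $f:L\to Y$ a holomorphic map. A ``chart along $f$'' is a holomorphic map
$$\hat f:U\times\Delta_r\to Y,$$
where $U$ is a neighborhood of $L$, such that $\hat f(x,0)=f(x)$ and $\p\hat f/\p w$ is invertible everywhere. By the inverse function theorem, $(x,w)\mapsto(x,\hat f(x,w))$ maps a neighborhood of $L\times\{0\}$ biholomorphically onto a neighborhood of the graph of $f|_L$. The following fact is standard.

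\begin{lemma} \ There is a chart along every holomorphic map $f:L\to Y$.
\end{lemma}

Proof. \ Let $O$ be a convex open neighborhood of $L$ on which $f$ is defined. The bundle $f^*TY$ is trivial on $O$ by Grauert's theorem. The graph of $f$ is a Stein submanifold of $O\times Y$, so it has a Stein neighborhood (\cite{Si}). By Cartan's Theorem B, a frame of $f^*TY$ extends to $d$ holomorphic vector fields on this neighborhood which are tangent to the factor $Y$. Apply their local flows successively to $(x,f(x))$ with times $w_1,\ldots,w_d$ and project to $Y$. This is a chart for $x$ near $L$ and $w$ small. \hfill q.e.d.

\bigskip
A ``bridge from $f$'' is a holomorphic map
$$\Sigma:U\times\Delta_r\times\Delta_r\times\bp^1\to Y$$
such that
\begin{equation}
\Sigma(x,a,b,0)=\hat f(x,a)\mand\Sigma(x,a,b,\infty)=\hat g(x,b), \tag{2.1}
\end{equation}
where $\hat f$ is a chart along $f$ and $\hat g$ is a chart along some holomorphic map $g:L\to Y$. There is no condition on $g$. We call $L$ ``good'' if there is a bridge from every holomorphic map $L\to Y$. This property is invariant under complex affine changes of coordinates.

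\begin{lemma} \ {\rm (i)} \ A point is good.

{\rm (ii)} \ Let $\iota:L'\to L$ and $f:L\to Y$ be holomorphic maps, where $L$ and $L'$ are convex sets. If there is a bridge from $f$, then there is a bridge from $f\circ\iota$.
\end{lemma}

Proof. \ (i) \ Given $y\in Y$, take a very free curve $C$ with $C(0)=y$. Its graph in $\bp^1\times Y$ has normal bundle $C^*TY$, and $H^1(\bp^1,C^*TY)=0$. By Kodaira's theorem \cite{Kd}, there is a holomorphic family of maps $C_s:\bp^1\to Y$ with $C_0=C$, parametrized by a neighborhood of $0$ in $H^0(\bp^1,C^*TY)$, whose derivative at $s=0$ is the identity. Since $H^1(\bp^1,C^*TY\otimes\co(-2))=0$, the map
$$s\mapsto(C_s(0),C_s(\infty))\in Y\times Y$$
is a submersion at $0$. Take a local section $s(a,b)$, where $a$ and $b$ are local coordinates centered at $C(0)$ and $C(\infty)$. Then $C_{s(a,b)}(t)$ is a bridge.

(ii) \ Take $\Sigma(\iota(x),a,b,t)$. \hfill q.e.d.

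\bigskip
We shall also use the following consequence of the Cauchy estimates and the contraction principle. Let $h$ be a holomorphic map from $\Delta_{\rho/2}^k$ to $\bc^{kd}$ with $|h|\le\eta$. If $\eta/\rho$ is smaller than a constant depending only on $kd$, then for each $W^*\in\Delta_{\rho/8}^k$ the equation
\begin{equation}
W+h(W)=W^* \tag{2.2}
\end{equation}
has a unique solution $W\in\Delta_{\rho/4}^k$. The solution depends holomorphically on $W^*$ and on any holomorphic parameters in $h$.

\section{Construction of holomorphic maps}

We treat two cases at the same time. In each of them we have a compact set $M$ and an open set $\cm$.

\medskip
(A) \ $M=\bp^1\times L$ with a convex set $L\subset\bc^{n-1}$, and $\cm=\bp^1\times U$ with a sufficiently small neighborhood $U$ of $L$.

(B) \ $\cm$ is a bounded strongly convex domain with smooth boundary in $\bc\times\bc^{n-1}$, and $M$ is its closure.

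\medskip
\noindent Points are written as $(\zeta,x)$ with $x\in\bc^{n-1}$, and we put $M_\zeta=\{x\mid(\zeta,x)\in M\}$.

Suppose that we are given a nonempty compact set $E\subset\bc$ and a smooth map $\Theta_0(\zeta,x,w)$ into $Y$, defined for $(\zeta,x)$ near $M$ and $w$ near $0\in\bc^d$. We assume the following.

\medskip
(3.1) \ $\Theta_0$ is holomorphic in $(x,w)$ and $\p\Theta_0/\p w$ is invertible.

(3.2) \ $\p\Theta_0/\p\bar\zeta=0$ for $(\zeta,x)\in\cm$ with $\zeta\notin E$.

(3.3) \ $M_\zeta$ is nonempty and good for every $\zeta\in E$.

\medskip
\noindent Fix a bounded open neighborhood $V$ of $E$ in $\bc$ and put $p=2n+3$. We introduce a second variable $w'\in\bc^d$ and write $W=(w,w')$.

\begin{lemma} \ There is a number $\rho>0$, and in case {\rm (A)} a choice of $U$, with the following property. For every $\varepsilon>0$ there are a smooth map $\Theta:\cm\times\Delta_\rho^2\to Y$ and a Borel map $A:\cm\times\Delta_\rho^2\to\bc^{2d}$, both holomorphic in $(x,W)$, such that$:$

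{\rm (i)} \ $\p\Theta/\p\bar\zeta=(\p\Theta/\p W)A$.

{\rm (ii)} \ $|A|\le m(\zeta)$ for a bounded Borel function $m$ which vanishes outside $V$ and satisfies $\|m\|_{L^p(\bc)}<\varepsilon$.

{\rm (iii)} \ $\Theta(\zeta,x,W)=\Theta_0(\zeta,x,w)$ for $\zeta\notin V$.

{\rm (iv)} \ In case {\rm (A)}, there are a point $\zeta_1\in V$ and a chart $\hat g:U\times\Delta_\rho\to Y$ such that $\Theta(\zeta_1,x,W)=\hat g(x,w')$.
\end{lemma}

Proof. \ Put
$$A_0=\Bigl({\p\Theta_0\over\p w}\Bigr)^{-1}{\p\Theta_0\over\p\bar\zeta}.$$
It is smooth, has values in $\bc^d$ and is holomorphic in $(x,w)$.

First we choose $\rho$. Let $\zeta_0\in E$. By (3.3) there is a bridge $\Sigma$ from the map $\Theta_0(\zeta_0,\cdot,0):M_{\zeta_0}\to Y$. Let $\hat f$ and $\hat g$ be its charts as in (2.1). Near $\{\zeta_0\}\times M_{\zeta_0}\times\{0\}$ we can write
$$\Theta_0(\zeta,x,w)=\hat f(x,a(\zeta,x,w)),$$
where $a$ is smooth, holomorphic in $(x,w)$, and zero for $\zeta=\zeta_0,\ w=0$. Differentiating, we get $\p a/\p\bar\zeta=(\p a/\p w)A_0$. So the map
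$$\Lambda(\zeta,x,w,w',t)=\Sigma(x,a(\zeta,x,w),w',t)$$
is holomorphic in $(x,W,t)$ and satisfies
\begin{equation}
{\p\Lambda\over\p\bar\zeta}={\p\Lambda\over\p w}A_0,\qquad \Lambda|_{t=0}=\Theta_0(\zeta,x,w),\qquad\Lambda|_{t=\infty}=\hat g(x,w'). \tag{3.4}
\end{equation}
It is defined near the closure of a set $N\times U_0\times\Delta_{\rho_0}^2\times\bp^1$, where $N$ is an open disc centered at $\zeta_0$ and $U_0$ is a bounded neighborhood of $M_{\zeta_0}$. Since $M$ is compact, we may shrink $N$ so that $M_\zeta\subset U_0$ for all $\zeta\in N$.

Finitely many of these discs $N_i$ cover $E$. Let $\Lambda_i$ be the corresponding maps. Take $\rho$ smaller than all the numbers $\rho_0$, and in case (A) take $U$ inside all the sets $U_0$. Shrinking $\rho$ and $U$ further, we may assume that $\Theta_0$ is defined near the closure of $\cm\times\Delta_\rho$. Then $|A_0|$ is bounded there by a constant $c_0>0$. By (3.4) and compactness, we have the following, uniformly in the other variables:

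\medskip
(3.5) \ For $t$ near $0$, the derivative $\p\Lambda_i/\p w$ has a bounded inverse.

(3.6) \ For $t$ near $\infty$, the derivative $\p\Lambda_i/\p w'$ has a bounded inverse. Moreover $\p\Lambda_i/\p w\to 0$ as $t\to\infty$.

\medskip
\noindent None of these choices depends on $\varepsilon$.

Now let $\varepsilon>0$ be given and put $V_0=V\cap\bigcup_iN_i$. By the Vitali covering theorem, there are disjoint closed discs $B_1,\ldots,B_k\subset V_0\ (k\ge 1)$, each contained in some $N_i$, which fill $V_0$ up to a set of arbitrarily small area. So we can choose them together with concentric closed discs $B''_j\subset B'_j\subset B_j$ of strictly increasing radii such that
\begin{equation}
c_0\cdot{\rm area}\Bigl(V_0-\bigcup_jB''_j\Bigr)^{1/p}<{\varepsilon\over 2}. \tag{3.7}
\end{equation}
Let $\zeta_j$ and $r_j$ be the center and the radius of $B'_j$. Take a smooth function $\chi_j$ which is $1$ near $B'_j$ and has compact support in the interior of $B_j$. For a positive integer $\ell$ define a smooth map $\phi_j:B_j\to\bp^1$ by
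$$\phi_j(\zeta)=\chi_j(\zeta)\Bigl({r_j\over\zeta-\zeta_j}\Bigr)^\ell.$$
It is holomorphic outside the support of $d\chi_j$. As $\ell\to\infty$, it tends to $\infty$ uniformly on $B''_j$, while $\phi_j$ and $\p\phi_j/\p\bar\zeta$ tend to $0$ uniformly on the support of $d\chi_j$.

For each $j$ choose $i$ with $B_j\subset N_i$, and put
$$\Theta(\zeta,x,W)=\Lambda_i(\zeta,x,W,\phi_j(\zeta))\quad\mbox{for }\zeta\in B_j.$$
For all other $\zeta$ put $\Theta=\Theta_0(\zeta,x,w)$. By (3.4) the map $\Theta$ is smooth and satisfies (iii). It satisfies (iv) because $\phi_1(\zeta_1)=\infty$. For $\zeta\in B_j$ we have
$${\p\Theta\over\p\bar\zeta}={\p\Lambda_i\over\p w}A_0+{\p\Lambda_i\over\p t}{\p\phi_j\over\p\bar\zeta},$$
where the derivatives of $\Lambda_i$ are taken at $t=\phi_j(\zeta)$ and the last term occurs only on the support of $d\chi_j$. For large $\ell$, we use (3.5) and (3.6) to define
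$$A=\begin{cases}
\bigl(0,\ (\p\Lambda_i/\p w')^{-1}(\p\Lambda_i/\p w)A_0\bigr) & \mbox{if }\zeta\in B''_j,\\[2pt]
\bigl(A_0+(\p\Lambda_i/\p w)^{-1}(\p\Lambda_i/\p t)(\p\phi_j/\p\bar\zeta),\ 0\bigr) & \mbox{if }\zeta\in{\rm supp}\,d\chi_j,\\[2pt]
(A_0,\ 0) & \mbox{otherwise.}
\end{cases}$$
Then $A$ is holomorphic in $(x,W)$ and (i) holds. It vanishes for $\zeta\notin V_0$ by (3.2). There are numbers $\sigma_\ell\to 0$ such that $|A|\le\sigma_\ell$ for $\zeta\in\bigcup_jB''_j$ and $|A|\le c_0+\sigma_\ell$ on the rest of $V_0$. In view of (3.7), this gives (ii) for large $\ell$. \hfill q.e.d.

\bigskip
Let $\mathcal F$ be the space of bounded Borel functions $\alpha$ on $\cm$ which are holomorphic in $x$ and vanish for $\zeta\notin V$.

\begin{lemma} \ There are a linear operator $T$ from $\mathcal F$ to the continuous functions on $\cm$ and a constant $c_1$ such that
$$\bar\p(T\alpha)=\alpha\,d\bar\zeta\mand\sup|T\alpha|\le c_1\|m\|_{L^p(\bc)}$$
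whenever $|\alpha|\le m(\zeta)$. In particular, $T\alpha$ is holomorphic in $x$, and it is holomorphic in all variables for $\zeta\notin\overline V$.
\end{lemma}

Proof. \ In case (A), and in case (B) with $n=1$, take the Cauchy transform in $\zeta$. The estimate follows from H\"older's inequality because $p>2$. In case (A) the transform vanishes at $\zeta=\infty$.

In case (B) the form $\alpha\,d\bar\zeta$ is $\bar\p$-closed in the sense of distributions, because $\alpha$ is holomorphic in $x$. Its norm in $L^p(\cm)$ is at most a constant multiple of $\|m\|_{L^p(\bc)}$. On a bounded strongly pseudoconvex domain in $\bc^n$ with smooth boundary, Henkin's integral operator is a linear solution operator for $\bar\p$. For $p>2n+2$ it maps $\bar\p$-closed $(0,1)$-forms with $L^p$ coefficients boundedly to H\"older continuous functions on the closure (\cite{Kr}). We take this operator. \hfill q.e.d.

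\begin{proposition} \ Let $\rho$ and $U$ be as in Lemma $3$. For every $\eta\in(0,\rho/4)$ there are a holomorphic map $F:\cm\times\Delta_{\rho/2}^2\to Y$ and continuous maps $v,v':\cm\times\Delta_{\rho/2}^2\to\bc^d$ such that$:$

{\rm (i)} \ $|v|,|v'|\le\eta$. Both maps are holomorphic in $(x,W)$, and also in $\zeta$ for $\zeta\notin\overline V$.

{\rm (ii)} \ $F(\zeta,x,W)=\Theta_0(\zeta,x,w+v(\zeta,x,W))$ for $\zeta\notin V$.

{\rm (iii)} \ In case {\rm (A)}, there are a point $\zeta_1\in V$ and a chart $\hat g$ such that $F(\zeta_1,x,W)=\hat g(x,w'+v'(\zeta_1,x,W))$.
\end{proposition}

Proof. \ Take $\Theta$ and $A$ from Lemma 3. Let $\mathcal B$ be the complete metric space of continuous maps $u:\cm\to\bc^{2d}$ which are holomorphic in $x$ and satisfy $\sup|u|\le\eta$. For $W\in\Delta_{\rho/2}^2$ and $u\in\mathcal B$, the components of $A(\zeta,x,W+u(\zeta,x))$ belong to $\mathcal F$. So we can consider the equation
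\begin{equation}
u=-T\bigl[A(\zeta,x,W+u(\zeta,x))\bigr]. \tag{3.8}
\end{equation}
The right hand side is bounded by $c_1\varepsilon$. By the Cauchy estimates, $A$ is Lipschitz on $\Delta_{3\rho/4}^2$ with constant $c_2m(\zeta)/\rho$, where $c_2$ depends only on $d$. Hence the right hand side of (3.8) is Lipschitz in $u$ with constant $c_1c_2\varepsilon/\rho$. Since $\rho$ and $c_1$ do not depend on $\varepsilon$, it is a contraction of $\mathcal B$ for small $\varepsilon$.

Let $u=(v,v')$ be the fixed point. The iterates starting from $0$ depend holomorphically on $W$ and converge uniformly, so $u$ is holomorphic in $W$. Together with Lemma 4 this proves (i). Put
$$F(\zeta,x,W)=\Theta(\zeta,x,W+u(\zeta,x,W)).$$
This map is continuous and is holomorphic in $(x,W)$. Fix $W$. Since $\bar\p u=-A\,d\bar\zeta$ is bounded, $u$ has first derivatives in $L^q_{\rm loc}$ for every finite $q$, and the chain rule applies. Lemma 3 (i) gives
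$${\p F\over\p\bar\zeta}={\p\Theta\over\p\bar\zeta}+{\p\Theta\over\p W}{\p u\over\p\bar\zeta}={\p\Theta\over\p W}(A-A)=0.$$
So $F$ is holomorphic. The assertions (ii) and (iii) follow from Lemma 3 (iii) and (iv). \hfill q.e.d.

\section{Proof of Theorem 2}

\begin{proposition} \ If $L\subset\bc^{n-1}$ is good and $I\subset\bc$ is a convex set, then $I\times L$ is good.
\end{proposition}

Proof. \ Let $f:I\times L\to Y$ be holomorphic. Take a chart $\hat f(\zeta,x,w)$ along $f$, defined for $\zeta$ in a convex open neighborhood $O$ of $I$. Choose a point $\zeta_0\in I$ and a smooth function $\chi:\bc\to[0,1]$ which is $1$ near $I$ and has compact support in $O$. Then
$$\beta(\zeta)=\zeta_0+\chi(\zeta)(\zeta-\zeta_0)$$
is a smooth map $\bp^1\to O$. The map $\Theta_0(\zeta,x,w)=\hat f(\beta(\zeta),x,w)$ satisfies (3.1)--(3.3) in case (A) with $E={\rm supp}\,d\chi$. Choose $V$ so that $\overline V\cap I=\emptyset$. Let $O'$ be a neighborhood of $I$ which is disjoint from $\overline V$ and on which $\chi=1$. Apply Proposition 1 with $\eta$ so small that (2.2) can be solved.

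Define a holomorphic map $\mu:O'\times\bp^1\to\bp^1$ by
$$\mu(\zeta,t)=\zeta_1+\Bigl({1\over\zeta-\zeta_1}+t\Bigr)^{-1}.$$
We have $\mu(\zeta,0)=\zeta$ and $\mu(\zeta,\infty)=\zeta_1$. For $(\zeta,x)\in O'\times U$ and $a,b\in\Delta_{\rho/8}$, solve the equations
$$w+v(\zeta,x,W)=a,\qquad w'+v'(\zeta_1,x,W)=b$$
for $W=(w,w')$. They have the form (2.2), with $(\zeta,x)$ as holomorphic parameters by Proposition 1 (i). So the solution $W(\zeta,x,a,b)$ is holomorphic. Put
$$\Sigma(\zeta,x,a,b,t)=F\bigl(\mu(\zeta,t),x,W(\zeta,x,a,b)\bigr).$$
This is holomorphic on $O'\times U\times\Delta_{\rho/8}^2\times\bp^1$. By Proposition 1 (ii) and (iii),
$$\Sigma(\zeta,x,a,b,0)=\hat f(\zeta,x,a)\mand\Sigma(\zeta,x,a,b,\infty)=\hat g(x,b).$$
Hence $\Sigma$ is a bridge from $f$. \hfill q.e.d.

\bigskip
By Lemma 2 (i) and Proposition 2, every closed polydisc is good. To reach arbitrary convex sets we cut by half-spaces.

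\begin{proposition} \ Suppose that all convex sets in $\bc^{n-1}$ are good. Let $L\subset\bc^n$ be a convex set and $H$ a closed real half-space such that $L'=L\cap H$ is nonempty. Let $f:L'\to Y$ be holomorphic.

{\rm (i)} \ $f$ is a uniform limit on $L'$ of holomorphic maps $L\to Y$.

{\rm (ii)} \ There are a closed polydisc $\Delta\subset\bc^d$ and holomorphic maps $F_0:L\times\Delta\to Y$ and $\varphi:L'\to\Delta$ such that $f(z)=F_0(z,\varphi(z))$ near $L'$.
\end{proposition}

Proof. \ We may assume $L'\ne L$. Choose linear coordinates $z=(\zeta,x)$ in which $H=\{\Re\zeta\le c\}$. Take a chart $\hat f(z,w)$ along $f$, defined for $z$ in a convex open neighborhood $O$ of $L'$. The set $L$ has a basis of neighborhoods which are strongly convex domains with smooth boundary. So we can choose such a domain $\cm\supset L$, with closure $M$, and a number $\delta>0$ such that
$$M\cap\{\Re\zeta\le c+3\delta\}\subset O$$
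and such that $L$ meets $\{\Re\zeta>c+2\delta\}$.

Let $\chi:\br\to[0,1]$ be a smooth function which is $1$ on $(-\infty,c+\delta]$ and $0$ on $[c+2\delta,\infty)$. Fix $z_0\in L'$ and put
$$\Theta_0(z,w)=\hat f\bigl(z_0+\chi(\Re\zeta)(z-z_0),w\bigr).$$
This is defined for $z$ near $M$, since $O$ is convex. It satisfies (3.1)--(3.3) in case (B) with
$$E=\{\zeta\mid M_\zeta\ne\emptyset,\ c+\delta\le\Re\zeta\le c+2\delta\}.$$
Choose $V\subset\{\Re\zeta>c+\delta/2\}$. Apply Proposition 1 and put $F_0(z,w)=F(z,w,0)$. This map is holomorphic on $\cm\times\Delta_{\rho/2}$. On the neighborhood $\cm\cap\{\Re\zeta<c+\delta/2\}$ of $L'$ we have
$$F_0(z,w)=\hat f(z,w+v(z,w,0)),$$
where $v$ is holomorphic and $|v|\le\eta$.

Taking $w=0$ and letting $\eta\to 0$, we get (i). For (ii), let $\eta$ be small, let $w=\varphi(z)$ be the solution of $w+v(z,w,0)=0$ given by (2.2), and let $\Delta$ be the closure of $\Delta_{\rho/4}$. \hfill q.e.d.

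\bigskip
Proof of Theorem 2. \ Let $L\subset\bc^n$ be a convex set, $f:L\to Y$ a holomorphic map and $R$ any closed polydisc containing $L$. By compactness there are closed half-spaces $H_1,\ldots,H_k$ containing $L$ such that $f$ is holomorphic on $R\cap H_1\cap\cdots\cap H_k$. Put
$$L_j=R\cap H_1\cap\cdots\cap H_j\quad(j=0,\ldots,k).$$

First we show by induction on $n$ that all convex sets in $\bc^n$ are good. For $n=0$ this is Lemma 2 (i). Assume it for $n-1$. The polydisc $L_0=R$ is good. Suppose that $L_{j-1}$ is good. By Proposition 2, the set $L_{j-1}\times\Delta$ is good for every closed polydisc $\Delta$. By Proposition 3 (ii), each holomorphic map $L_j\to Y$ factors through such a set. So $L_j$ is good by Lemma 2 (ii). Thus $L_k$ is good and there is a bridge from $f$. This completes the induction.

Proposition 3 is now available in every dimension. Using its assertion (i) for $L_k\subset L_{k-1}\subset\cdots\subset L_0$, we see that $f$ is a uniform limit on $L$ of holomorphic maps $R\to Y$.

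Finally, fix a complete Riemannian metric on $Y$, a number $\varepsilon>0$ and closed polydiscs $L\subset R_1\subset R_2\subset\cdots$ whose interiors exhaust $\bc^n$. We can choose successively holomorphic maps $f_j:R_j\to Y$ such that $f_1$ is within $\varepsilon/2$ of $f$ on $L$ and $f_{j+1}$ is within $2^{-j-1}\varepsilon$ of $f_j$ on $R_j$. They converge locally uniformly to a holomorphic map $\bc^n\to Y$ which is within $\varepsilon$ of $f$ on $L$. \hfill q.e.d.

\section{Proof of Theorem 1}

We return to the notation of Section 1.1. The bundle $TX$ is generated by its global sections. So for every nonconstant rational curve $C:\bp^1\to X$ we have $C^*TX\cong\bigoplus\co(a_i)$ with all $a_i\ge 0$; such a curve is called ``free''. Let $T^+_C\subset C^*TX$ be the sum of the summands with $a_i>0$, and put
$$\nu(C)=\dim H^0(\bp^1,C^*T^*X).$$
For each $t\in\bp^1$, evaluation identifies $H^0(\bp^1,C^*T^*X)$ with the annihilator of $T^+_C(t)$ in $T^*_{C(t)}X$. Hence $\nu(C)$ is the codimension of $T^+_C(t)$, and $C$ is very free exactly when $\nu(C)=0$.

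\begin{lemma} \ Let $Y_0$ be an open subset of $X$. Consider the nonconstant rational curves contained in $Y_0$.

{\rm (i)} \ If $C_1(t_1)=C_2(t_2)$ for two such curves, then there is a third one, $C_3$, whose homology class is $[C_1]+[C_2]$ and which satisfies
$$\nu(C_3)\le{\rm codim}\bigl(T^+_{C_1}(t_1)+T^+_{C_2}(t_2)\bigr).$$

{\rm (ii)} \ If $\nu(C)$ is minimal among these curves, then $T^+_C=C^*\mathcal D$ for a $G_\bc$-invariant subbundle $\mathcal D$ of $TX$.
\end{lemma}

Proof. \ (i) \ Glue $t_1$ to $t_2$. The result is a tree of free rational curves in a smooth projective variety, and every such tree can be smoothed (\cite{Ko} II.7.6). The nearby smooth fibers $C_3$ lie in $Y_0$ and have the stated class. The sections of $T^*X$ over the tree correspond to the covectors which annihilate both $T^+_{C_1}(t_1)$ and $T^+_{C_2}(t_2)$. So the inequality follows by semicontinuity.

(ii) \ Let $g$ be an element of the stabilizer of $C(t)$ which is close to the identity. Then $gC\subset Y_0$. Applying (i) to $C$ and $gC$ and using the minimality, we get $gT^+_C(t)=T^+_C(t)$. The stabilizer is connected, so it preserves $T^+_C(t)$. Therefore $T^+_C(t)$ is the fiber of a $G_\bc$-invariant subbundle $\mathcal D_t$ of $TX$. There are only finitely many invariant subbundles, because a maximal torus of $P$ acts on the tangent space at the base point with distinct weights. By continuity $\mathcal D_t$ does not depend on $t$. \hfill q.e.d.

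\begin{proposition} \ Suppose that $S$ is not degenerate, and let $U$ be an open subset of $G_\bc$. Then every point of $US$ lies on a very free rational curve contained in $US$.
\end{proposition}

Proof. \ After a translation we may assume that $e\in U$ and that the given point $y$ lies in $S$. Choose an open neighborhood $N=N^{-1}$ of $e$ which is invariant under conjugation by $K$ and satisfies $NN\subset U$. Put $Y_0=NS$.

The orbit $S$ is a flag manifold of $K_\bc$, and it has positive dimension because it is not degenerate. So there is a rational curve $C'$ which is very free in $S$. Let $C$ be a nonconstant rational curve in $Y_0$ with $\nu(C)$ minimal. Since $K$ is transitive on $S$, some translate of $C'$ by an element of $NK$ meets $C$. This translate lies in $Y_0$. By Lemma 5 (i) we get a curve $C_3$ in $Y_0$ of class $[C]+[C']$ for which $\nu(C_3)$ is again minimal. Let $\mathcal D$ be the subbundle given by Lemma 5 (ii) for $C_3$.

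The line bundle $\mathcal L=\det(TX/\mathcal D)$ is generated by its global sections and has degree $0$ on $C_3$. Its degrees on $C$ and $C'$ are nonnegative, so both are $0$. Hence the morphism defined by $\mathcal L$ is constant on $C'$ and on all its deformations in $S$. The deformations which fix $C'(0)$ cover an open subset of $S$. So the morphism is constant on $S$. By the Borel-Weil theorem it is the projection $X\to G_\bc/Q$ for some parabolic subgroup $Q\supset P$, followed by an embedding. Since $S$ is not degenerate, we have $Q=G_\bc$, and $\mathcal L$ is trivial.

Choose global sections of $TX/\mathcal D$ which form a basis at one point. Their exterior product is a nonzero section of the trivial bundle $\mathcal L$, so they form a basis everywhere. Thus $TX/\mathcal D$ is trivial. But $X$ has no nonzero holomorphic $1$-form. Hence $\mathcal D=TX$ and $C_3$ is very free.

The curve $C_3$ passes through a point $gs$ with $g\in N$ and $s\in S$. Take $k\in K$ with $ks=y$. Then $kg^{-1}C_3$ is very free, passes through $y$ and lies in $kNNS=NNS\subset US$. \hfill q.e.d.

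\bigskip
Proof of Theorem 1. \ Suppose (iii). If $U$ is a nonempty connected open subset of $G_\bc$, then $US$ is a connected open subset of $X$. It is Oka by Proposition 4 and Theorem 2. Taking $U=D$ and using (1.1), we get (i).

Suppose (i). A nonconstant holomorphic function on $S'$ is nonconstant on some holomorphic disc, and hence on an entire curve which approximates this disc. By Liouville's theorem it is unbounded. This proves (ii).

Finally, suppose that $S$ is degenerate, and let $\pi:X\to G_\bc/Q$ contract $S$ to a point $z_0$, with $Q\ne G_\bc$. Then $\pi(S')=G_\br z_0$ is open in $G_\bc/Q$, and the stabilizer of $z_0$ in $G_\br$ contains $K$. A closed subgroup containing $K$ is generated by $K$ and some simple factors of $G_\br$. So $\pi(S')$ is a Riemannian symmetric space of noncompact type with an invariant complex structure, that is, a bounded symmetric domain of positive dimension. Composing its coordinate functions with $\pi$, we see that (ii) fails. \hfill q.e.d.

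\begin{thebibliography}{AKZ}

\bibitem[AG]{AG} D. N. Akhiezer and S. G. Gindikin, {\it On Stein extensions of real symmetric spaces}, Math. Ann. {\bf 286} (1990), 1--12.

\bibitem[AF]{AF} A. Alarc\'on and F. Forstneri\v c, {\it Oka-$1$ manifolds}, Math. Z. {\bf 311} (2025).

\bibitem[AKZ]{AKZ} I. Arzhantsev, S. Kaliman and M. Zaidenberg, {\it Varieties covered by affine spaces, uniformly rational varieties and their cones}, Adv. Math. {\bf 437} (2024).

\bibitem[AHS]{AHS} M. F. Atiyah, N. J. Hitchin and I. M. Singer, {\it Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A {\bf 362} (1978), 425--461.

\bibitem[BW]{BW} O. Benoist and O. Wittenberg, {\it The tight approximation property}, J. Reine Angew. Math. {\bf 776} (2021), 151--200.

\bibitem[CW]{CW} F. Campana and J. Winkelmann, {\it Dense entire curves in rationally connected manifolds}, Algebr. Geom. {\bf 10} (2023), 521--553.

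\bibitem[FH]{FH} G. Fels and A. Huckleberry, {\it Characterization of cycle domains via Kobayashi hyperbolicity}, Bull. Soc. Math. France {\bf 133} (2005), 121--144.

\bibitem[F1]{F1} F. Forstneri\v c, {\it Runge approximation on convex sets implies the Oka property}, Ann. of Math. {\bf 163} (2006), 689--707.

\bibitem[F2]{F2} F. Forstneri\v c, {\it Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.

\bibitem[F3]{F3} F. Forstneri\v c, {\it Surjective holomorphic maps onto Oka manifolds}, in: Complex and Symplectic Geometry, Springer INdAM Ser. {\bf 21}, 2017, 73--84.

\bibitem[FW]{FW} F. Forstneri\v c and E. F. Wold, {\it Oka domains in Euclidean spaces}, Int. Math. Res. Not. (2024), 1801--1824.

\bibitem[Go]{Go} A. Gournay, {\it A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. {\bf 22} (2012), 311--351.

\bibitem[GRT]{GRT} P. Griffiths, C. Robles and D. Toledo, {\it Quotients of non-classical flag domains are not algebraic}, Algebr. Geom. {\bf 1} (2014), 1--13.

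\bibitem[Gr]{Gr} M. Gromov, {\it Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. {\bf 2} (1989), 851--897.

\bibitem[HHL]{HHL} T. Hayama, A. Huckleberry and Q. Latif, {\it Pseudoconcavity of flag domains: the method of supporting cycles}, arXiv:1711.09333.

\bibitem[Hu]{Hu} A. Huckleberry, {\it Hyperbolicity of cycle spaces and automorphism groups of flag domains}, Amer. J. Math. {\bf 135} (2013), 291--310.

\bibitem[KZ]{KZ} S. Kaliman and M. Zaidenberg, {\it Algebraic Gromov's ellipticity of cubic hypersurfaces}, Proc. Steklov Inst. Math. (2025).

\bibitem[Kd]{Kd} K. Kodaira, {\it A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. {\bf 75} (1962), 146--162.

\bibitem[Ko]{Ko} J. Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[Kr]{Kr} S. G. Krantz, {\it Optimal Lipschitz and $L^p$ regularity for the equation $\bar\p u=f$ on strongly pseudo-convex domains}, Math. Ann. {\bf 219} (1976), 233--260.

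\bibitem[Ku1]{Ku1} Y. Kusakabe, {\it Elliptic characterization and localization of Oka manifolds}, Indiana Univ. Math. J. {\bf 70} (2021), 1039--1054.

\bibitem[Ku2]{Ku2} Y. Kusakabe, {\it Oka properties of complements of holomorphically convex sets}, Ann. of Math. {\bf 199} (2024), 899--917.

\bibitem[M1]{M1} T. Matsuki, {\it Orbits on affine symmetric spaces under the action of parabolic subgroups}, Hiroshima Math. J. {\bf 12} (1982), 307--320.

\bibitem[M2]{M2} T. Matsuki, {\it Stein extensions of Riemann symmetric spaces and some generalization}, arXiv:math/0208175.

\bibitem[M3]{M3} T. Matsuki, {\it Equivalence of domains arising from duality of orbits on flag manifolds}, arXiv:math/0309314.

\bibitem[R]{R} J.-P. Rosay, {\it Approximation of non-holomorphic maps, and Poletsky theory of discs}, J. Korean Math. Soc. {\bf 40} (2003), 423--434.

\bibitem[Si]{Si} Y.-T. Siu, {\it Every Stein subvariety admits a Stein neighborhood}, Invent. Math. {\bf 38} (1976), 89--100.

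\bibitem[T]{T} C. H. Taubes, {\it The existence of anti-self-dual conformal structures}, J. Differential Geom. {\bf 36} (1992), 163--253.

\bibitem[W]{W} J. A. Wolf, {\it The action of a real semisimple group on a complex flag manifold I}, Bull. Amer. Math. Soc. {\bf 75} (1969), 1121--1237.

\end{thebibliography}

\end{document}
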